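\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{Stable Maps to a Homogeneous Space Which Cannot All Be Real}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $X$ a symplectic flag variety with its split real structure, we
construct enumerative problems, given by Schubert varieties in general
position, which have non-real solutions for every real choice of the
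flags. One Schubert problem for $\Sp(12)$ has $80$ solutions, of which at
most $64$ can be real. Thus Vakil's theorem on the reality of the Schubert
calculus of Grassmannians does not extend to all flag varieties. For
rational curves, and the holomorphic discs they double, the largest
attainable proportion of real solutions can be arbitrarily small. All of
our bounds are sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a flag variety of a split real semisimple group, and let
$X(\rr)\subset X$ be its real locus. Netser Zernik \cite{zernik} showed
that the stable discs mapping to $(X,X(\rr))$ form compact orbifolds with
corners, which are obtained from the moduli spaces of closed maps, without
perturbations, by cutting real curves in half. Counting the discs that meet
given real Schubert varieties is therefore a problem about actual real
rational curves. The answer depends on the position of the constraints, and
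one would like to know its range. Lower bounds come from invariant signed
counts, such as those of Welschinger \cite{welschinger}, when these exist.
The natural upper bound comes from the number of complex solutions. Whether
it is attained is an instance of Fulton's question
\cite[p.~55]{fulton}, which was repeated for flag varieties by Fulton and
Pragacz \cite[\S9.8]{fulton-pragacz}.

The known results all point the same way. Vakil \cite{vakil} proved that
every Schubert problem on a Grassmannian can have only real solutions, and
Mukhin, Tarasov and Varchenko \cite{mtv} gave explicit flags that achieve
this. All solutions can be real for intersections of Schubert divisors in
flag varieties of type $A$ and in maximal orthogonal Grassmannians
\cite{sottile-unreal}, for parameterized rational curves in a Grassmannian
subject to codimension one conditions \cite{sottile-curves}, for conics
meeting linear subspaces of $\pp^n$ \cite{brugalle-puignau}, and for the
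$3264$ conics tangent to five conics \cite{rtv}. \emph{Particular} real
flags may give no real solutions at all \cite{sottile-unreal}. But Sottile
\cite[\S3]{sottile-survey} pointed out that, among problems whose conditions
are imposed by independent general figures, none was known to have non-real
solutions for \emph{every} real choice of the figures. To our knowledge this
has remained so.

We will show that such problems exist, already in the Schubert calculus of
the symplectic group, and determine exactly how many of their solutions can
be real. We begin by fixing the terminology.

\begin{defn}\label{def:problems}
Let $G$ be a connected semisimple group, split over $\rr$, and let $X$ be
its quotient by a real parabolic subgroup. Let
$\Omega_1,\dots,\Omega_k\subset X$ be real Schubert varieties, and let
$g=(g_1,\dots,g_k)\in G^k$.
\begin{itemize}
\item If the codimensions of the $\Omega_i$ add up to $\dim X$, they form a
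\emph{Schubert problem}. Its \emph{solutions} are the points of
$g_1\Omega_1\cap\dots\cap g_k\Omega_k$.
\item If $0\neq d\in H_2(X)$ and the codimensions add up to
$\dim\overline{\mm}_{0,k}(X,d)$, they form a \emph{Gromov--Witten problem}
of class $d$. Its \emph{solutions} are the stable maps in
$\ev^{-1}(g_1\Omega_1\times\dots\times g_k\Omega_k)$.
\end{itemize}
We write $N$ for the number of solutions for general $g$, and $N^{\rr}$ for
the \emph{largest} number of real solutions for general $g\in G(\rr)^k$. The
problem is \emph{fully real} if $N^{\rr}=N$.
\end{defn}

Here ``general'' means outside a proper Zariski closed subset. For general
$g$ the solutions form a finite reduced scheme, so $N$ is the corresponding
intersection number, and in the second case all solutions have smooth domain
\cite{kleiman}, \cite[Lemma~14]{fulton-pandharipande}. The number of real
solutions is locally constant wherever the intersection is transverse. So
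$N^{\rr}$ does not depend on which closed subset we remove, and it bounds the
number of real solutions for every transverse real position.

Let $m=2r$, and equip $\cc^{2m}$ with its standard real symplectic form. Set
\[
X_m=\{V\subset\Lambda\subset\cc^{2m}\;:\;\dim V=2,\ \Lambda\text{ is Lagrangian}\}.
\]
A Lagrangian subspace $L$ and an isotropic subspace $K$ of dimension $m-1$
determine Schubert varieties in $X_m$:
\begin{align*}
\Omega(L)&=\{V\cap L\neq0,\ \ \dim\Lambda\cap L\geq r\},\\
\Omega'(K)&=\{V\cap K^{\perp}\neq0,\ \ \dim\Lambda\cap K\geq r-2\}.
\end{align*}
Our main result is the following theorem, proved in
Section~\ref{sec:schubert}.

\begin{thm}\label{thm:schubert}
Let $m\geq6$ be even. Then $\Omega(L_1),\Omega(L_2),\Omega(L_3),\Omega'(K)$
form a Schubert problem on $X_m$ with
\[
N=(2m-2)\,2^{m-3}\qquad\text{and}\qquad N^{\rr}=(m+2)\,2^{m-3}.
\]
In particular, this problem is not fully real.
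\end{thm}

\begin{example}\label{ex:80}
Fix three general real Lagrangians $L_1,L_2,L_3\subset\cc^{12}$ and a
general real isotropic $5$-plane $K$. We look for a Lagrangian $\Lambda$ and
a $2$-plane $V\subset\Lambda$ such that $\Lambda$ meets $K$ non-trivially
and meets each $L_i$ in dimension at least three, while $V$ meets
$L_1,L_2,L_3$ and $K^\perp$ non-trivially. There are $80$ solutions. At least
$16$ of them are not real, however the four subspaces are chosen.
\end{example}

\begin{cor}\label{cor:complete}
For every $n\geq6$, the variety of complete isotropic flags in $\cc^{2n}$
carries a Schubert problem with $N=80$ and $N^{\rr}=64$.
\end{cor}

For curves the failure begins in rank three, and it is more drastic. Let
$n=2s+1$ and set
\[
Y_n=\{\ell\subset\Lambda\subset\cc^{2n}\;:\;\dim\ell=1,\ \Lambda\text{ is Lagrangian}\}.
\]
For $L$ Lagrangian and $j\geq1$, let $\Omega_j(L)\subset Y_n$ be the Schubert
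variety defined by $\ell\subset L$ and $\dim\Lambda\cap L\geq j$. Let
$d\in H_2(Y_n)$ be the class whose images in $\pp^{2n-1}$ and in the
Lagrangian Grassmannian are both the class of a line.

\begin{thm}\label{thm:curves}
Let $n=2s+1\geq3$. Then
$\Omega_{s+1}(L_1),\Omega_{s+1}(L_2),\Omega_{s+1}(L_3),\Omega_s(L_4)$ form a
Gromov--Witten problem of class $d$ on $Y_n$ with
\[
N=n\,2^{n-2}\qquad\text{and}\qquad N^{\rr}=2^{n-1}.
\]
Thus at most a fraction $2/n$ of the solutions can be real.
\end{thm}

Each real solution in Theorem~\ref{thm:curves} is the double of exactly two
stable discs with four boundary marked points, one for each orientation of
its real circle. So the largest possible number of discs satisfying the
constraints is $2^n$, whereas the closed Gromov--Witten invariant allows
$n2^{n-1}$.

\begin{example}
For $n=3$, the four Lagrangians determine a pencil of real plane conics with
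a distinguished smooth member. The six solutions turn out to correspond to
the points where this conic meets the sides of the self-polar triangle of
the pencil. If the triangle is real, the equation of the conic is diagonal
and two of its three coefficients have the same sign. So one side meets the
conic in non-real points.
\end{example}

The proof of Theorem~\ref{thm:schubert} goes as follows. The four subspaces
determine a real rational function $Q/P$ of degree $m$, and the solutions
fiber over its critical points:
\begin{equation}\label{eq:fibration}
\{h\in\cc[t]/(\chi_c):h^2Q=1\}/\pm1\ \hookrightarrow\ \{\text{solutions}\}
\ \longrightarrow\ \{c:(Q/P)'(c)=0\}.
\end{equation}
Here $\chi_c$ is the polynomial whose roots are the other $m-2$ points at
which $Q/P$ takes the same value as at $c$. There is no obstruction in the
base or in a single fiber: all the critical points can be real, and so can
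all the points of a fiber. The obstruction is global. For the fiber over $c$
to be real, $Q$ must have the same sign at all the roots of $\chi_c$. But as
we go once around the real pencil $P-vQ$, the signs of $Q$ at the real roots
are reversed, and they can only change two at a time, at the critical
points. This forces many critical points to have non-real solutions above
them.

The use of four middle-dimensional subspaces to give a Schubert problem
extra structure is due to Derksen (see \cite[\S5]{vakil}). Fibrations of
Schubert problems appear in the work of Ruffo, Sivan, Soprunova and Sottile
\cite{rsss}. Our description of the fiber in (\ref{eq:fibration}) is a variant
of the classical description of the maximal linear subspaces of an
intersection of two quadrics, see \cite{reid,wang}.

We do not settle the question in type $A$, where Vakil \cite{vakil}
expected a positive answer and where Hodges and Yin \cite{hodges-yin} have
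recently extended his transversality theorem to all flag varieties. Nor do we
settle it for the orthogonal groups, or for rational curves through general
points of $\pp^2$.

Section~\ref{sec:curves} contains the proof of Theorem~\ref{thm:curves}.
Section~\ref{sec:tools} collects the general facts that both proofs, and the
corollary, rely on:
\begin{itemize}
\item a normal form for Lagrangian subspaces in terms of a quadratic form,
\item a model for a self-adjoint operator with a cyclic vector,
\item the count of almost invariant isotropic subspaces, over $\cc$ and over $\rr$,
\item the lifting of Schubert varieties from a fiber.
\end{itemize}

\section{Proof of Theorem \ref{thm:schubert}}\label{sec:schubert}

\subsection{The Schubert varieties}\label{subsec:varieties}

The sets $\Omega(L)$ and $\Omega'(K)$ are closed, and are stable under any
Borel subgroup that preserves $L$, respectively $K$. To see that they are
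Schubert varieties we need only check that they are irreducible.

The set $\Omega(L)$ is the image of the variety of tuples
$(S,\ell,\Lambda,V)$ with
\[
S\subset L,\quad\dim S=r,\qquad\ell\subset S\subset\Lambda,\quad\dim\ell=1,
\qquad\ell\subset V\subset\Lambda.
\]
This variety is a tower of bundles with irreducible fibers. Next, note that
$\dim\Lambda\cap K^\perp=\dim\Lambda\cap K+1$ for every Lagrangian $\Lambda$.
It follows that $\Omega'(K)$ is the image of the variety of tuples
$(S,S',\ell,\Lambda,V)$ with
\[
S\subset K,\quad S\subset S'\subset K^\perp,\qquad
\ell\subset S'\subset\Lambda,\qquad\ell\subset V\subset\Lambda,
\]
where $S,S',\ell$ have dimensions $r-2,r-1,1$. Any such $S'$ is isotropic, so
this is again a tower of bundles with irreducible fibers.

We will see that the intersection of four general translates is finite and
non-empty. By Kleiman's theorem \cite{kleiman} the codimensions then add up
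to $\dim X_m$, and $N$ is the number of points in the intersection.

\subsection{The rational function}\label{subsec:function}

Let $L_1,L_2,L_3,K$ be general. By Lemma~\ref{lem:normal} we may identify
$\cc^{2m}$ with $U\oplus U$, where $U$ carries a non-degenerate symmetric
form $q$, so that
\[
L_1=U\oplus0,\qquad L_2=0\oplus U,\qquad L_3=\{(x,x)\},\qquad
K=\{(x,Tx):q(b,x)=0\}.
\]
Here $T$ is a self-adjoint operator and $0\neq b\in U$. We have
\begin{equation}\label{eq:Kperp}
K^\perp=\{(x,Tx+\sigma b):x\in U,\ \sigma\in\cc\}.
\end{equation}
Define polynomials $P,Q$ and a rational function $F$ by
\[
P(t)=\det(t-T),\qquad F(t)=\frac{Q(t)}{P(t)}=q\big(b,(t-T)^{-1}b\big).
\]
Consider the following condition.
\begin{itemize}
\item[(G)] The vector $b$ is cyclic for $T$, the polynomials $P$ and $Q$ have
simple roots, $\deg Q=m-1$, and $F$ has $2m-2$ distinct critical points in
$\cc$ with pairwise distinct critical values.
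\end{itemize}
This is a Zariski open condition on $(T,b)$, and
\S\ref{subsec:sharp} shows that it is non-empty. So we may assume that it
holds. If the four subspaces are real we may also take $U,q,T,b$ to be real.
Indeed, the pairs $(T,b)$ giving a fixed real $K$ are obtained from one real
pair by rescaling $b$ and adding a multiple of $q(b,\cdot)\,b$ to $T$, so the
real pairs are Zariski dense among them.

Assume (G). Then $P$ and $Q$ are coprime by Lemma~\ref{lem:model}, and the
critical points of $F$ are simple and are not roots of $PQ$. For $v\in\cc$ put
\[
P_v=P-vQ,
\]
a monic polynomial of degree $m$ which is coprime to $Q$. For a critical point
$c$ put $v_c=1/F(c)$. Then
\[
P_{v_c}=(t-c)^2\chi_c,
\]
where $\chi_c$ is monic of degree $m-2$, has simple roots, and does not vanish
at $c$.

\subsection{The plane $V$}

By Lemma~\ref{lem:doubles}, an isotropic plane which meets $L_1,L_2,L_3$ has
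the form $V=\langle e\rangle\oplus\langle e\rangle$, where $e\neq0$ and
$q(e,e)=0$.

\begin{lem}\label{lem:V}
Such a plane meets $K^\perp$ if and only if $e$ is proportional to
$(c-T)^{-1}b$ for a critical point $c$ of $F$. Distinct critical points give
distinct planes.
\end{lem}

\begin{proof}
The leading coefficient of $Q$ is $q(b,b)$, so $b$ is not isotropic and $e$ is
not proportional to $b$. By (\ref{eq:Kperp}), $V$ therefore meets $K^\perp$ if
and only if $(c-T)e=\sigma b$ for some $c,\sigma\in\cc$, and then $c$ is
unique. Since $T$ is self-adjoint with simple spectrum, its eigenvectors are
not isotropic, so $\sigma\neq0$. The cyclic vector $b$ thus lies in the image
of $c-T$, which is $T$-invariant, and so $c-T$ is invertible. After rescaling,
$e=(c-T)^{-1}b$. Finally, for this vector
\[
q(e,e)=q\big(b,(c-T)^{-2}b\big)=-F'(c).\qedhere
\]
\end{proof}

\subsection{The Lagrangian $\Lambda$}\label{subsec:Lambda}

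Fix a critical point $c$. Write $e=(c-T)^{-1}b$, $v=v_c$ and $\chi=\chi_c$,
and consider the self-adjoint operator
\[
T_v=T+v\,q(b,\cdot)\,b.
\]
It agrees with $T$ on $b^\perp$, and $b$ is a cyclic vector for it. The
formulas for a rank one perturbation give
\[
\det(t-T_v)=P(1-vF)=P_v,\qquad
q\big(b,(t-T_v)^{-1}b\big)=\frac{F}{1-vF}=\frac{Q}{P_v}.
\]
Since $q(b,e)=F(c)=1/v$, we also have $T_ve=Te+b=ce$.

By Lemma~\ref{lem:model} we can identify $(U,q,T_v)$ with the space
$E(P_v,Q)=\cc[t]/(P_v)$ of Definition~\ref{def:E}, where $T_v$ acts as
multiplication by $t$. The eigenvector $e$ becomes a multiple of $(t-c)\chi$.
The pairing of $(t-c)\chi$ with $f$ is $f(c)Q(c)$, so $e^\perp$ is the ideal
generated by $t-c$. The map $f\mapsto(t-c)f$ now induces an isometry
\begin{equation}\label{eq:reduction}
E(\chi,Q)\simeq e^\perp/\langle e\rangle
\end{equation}
which commutes with multiplication by $t$. It is defined over $\rr$ if the
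four subspaces and $c$ are real.

Let $\Lambda\supset V$ be a Lagrangian. By Lemma~\ref{lem:doubles}, it meets
each $L_i$ in dimension at least $r$ if and only if $\Lambda=W\oplus W$, where
$W\subset U$ is an isotropic $r$-dimensional subspace containing $e$. Such
subspaces correspond to isotropic subspaces
$\overline W=W/\langle e\rangle\subset E(\chi,Q)$ of dimension $r-1$. Since
$q(b,e)\neq0$, the projection $W\cap b^\perp\to\overline W$ is an isomorphism.
Hence
\[
\Lambda\cap K\ \simeq\ \{x\in W\cap b^\perp:T_vx\in W\}
\ \simeq\ \{f\in\overline W:tf\in\overline W\}.
\]
So $\dim\Lambda\cap K\geq r-2$ if and only if $\overline W$ is almost
invariant in the sense of \S\ref{subsec:almost}. By
Proposition~\ref{prop:almost}(a), applied with $s=r-1$, there are $2^{m-3}$
such subspaces. This establishes (\ref{eq:fibration}), and shows that
\[
N=(2m-2)\,2^{m-3}.
\]

\subsection{The number of real solutions}

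From now on the four subspaces are real. A solution is real if and only if $c$
and $\overline W$ are real. For non-negative integers $p_+,p_-$ with even sum,
set
\[
\nu(p_+,p_-)=2^{p_+/2}\,\delta_{p_-,0}+2^{p_-/2}\,\delta_{p_+,0}.
\]
For a real critical point $c$, let $p_+(c)$ and $p_-(c)$ be the numbers of real
roots of $\chi_c$ at which $Q$ is positive and negative, respectively. We call
\[
w(c)=2^{1-r}\,\nu\big(p_+(c),p_-(c)\big)
\]
the \emph{weight} of $c$. By Proposition~\ref{prop:almost}(b), the number of
real solutions is
\begin{equation}\label{eq:real count}
2^{m-3}\sum_{c\in\rr,\ F'(c)=0}w(c).
\end{equation}
Recall that $r\geq3$ and $p_+(c)+p_-(c)\leq2r-2$. Thus $w(c)=1$ if
$(p_+(c),p_-(c))$ is $(2r-2,0)$ or $(0,2r-2)$, and $w(c)\leq1/2$ otherwise.

\subsection{The upper bound}

\begin{prop}\label{prop:bound}
The sum of the weights of the real critical points is at most $m+2$.
\end{prop}

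\begin{proof}
For $v\in\rr$ which is not of the form $v_c$ with $c$ real, let
$\mathbf p(v)=(p_+,p_-)$ record the numbers of real roots of $P_v$ at which $Q$
is positive and negative. The sum $p_++p_-$ is even, since $m$ is even. We need
two properties of this function.

First, $\mathbf p$ is locally constant, because $P_v$ is monic and coprime to
$Q$, and its real roots are simple. As $v$ crosses $v_c$ with $c$ real, two
real roots appear or disappear near $c$, and the other real roots pass through
those of $\chi_c$. So on one side of $v_c$ we have
$\mathbf p=(p_+(c),p_-(c))$. On the other side $\mathbf p$ exceeds this by
$(2,0)$ if $Q(c)>0$, and by $(0,2)$ if $Q(c)<0$.

Second, $\mathbf p(+\infty)$ is obtained from $\mathbf p(-\infty)$ by swapping
the two entries. Indeed, for large $|v|$ the real roots of $P_v$ consist of one
root near each real root of $Q$, and one root of large absolute value. The sign
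of $P$ at each of these roots is independent of the sign of $v$; at the large
root it is positive, since $m$ is even. But at a root $\lambda$ of $P_v$ we
have $Q(\lambda)=P(\lambda)/v$.

Now define
\[
\Psi(p_+,p_-)=\frac{p_+-p_-}{2}
-2^{1-r}\big(2^{p_+/2}\,\delta_{p_-,0}-2^{p_-/2}\,\delta_{p_+,0}\big).
\]
This function changes sign when the two entries are swapped, and it satisfies
\begin{align*}
\Psi(p_++2,p_-)-\Psi(p_+,p_-)&=1-2^{1-r}\nu(p_+,p_-),\\
\Psi(p_+,p_-)-\Psi(p_+,p_-+2)&=1-2^{1-r}\nu(p_+,p_-).
\end{align*}
Put $\psi(v)=\Psi(\mathbf p(v))$. By the first property, $\psi$ is a step
function which jumps by $\pm(1-w(c))$ at $v_c$. By the second,
$\psi(+\infty)=-\psi(-\infty)$. Hence, for every $v$,
\begin{equation}\label{eq:variation}
\sum_c\big(1-w(c)\big)\ \geq\
|\psi(v)-\psi(-\infty)|+|\psi(v)-\psi(+\infty)|\ \geq\ 2|\psi(v)|,
\end{equation}
where the sum is over the real critical points. There are at most $2m-2$ of
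these.

If every weight is at most $1/2$, the sum of the weights is at most $m-1$.
Otherwise some $c$ has weight $1$. On one side of $v_c$ the pair $\mathbf p$ is
then $(2r-2,0)$ or $(0,2r-2)$, and there $|\psi|=r-2$. By
(\ref{eq:variation}),
\[
\sum_cw(c)\leq(2m-2)-(2r-4)=m+2.\qedhere
\]
\end{proof}

\subsection{The bound is attained}\label{subsec:sharp}

The function $f(t)=2t/(t^2+1)$ has a minimum $-1$ at $t=-1$, a maximum $1$ at
$t=1$, and positive derivative in between. Choose
$0<a_1<\dots<a_{r-1}<1$ and put $y_j=f(a_j)$, so that
$0<y_1<\dots<y_{r-1}<1$. For small $\epsilon>0$ consider
\[
F(t)=f(t)+\sum_{j=1}^{r-1}f\Big(\frac{t-a_j}{\epsilon}\Big).
\]
We have $F=Q/P$, where
\[
P=(t^2+1)\prod_{j=1}^{r-1}\big((t-a_j)^2+\epsilon^2\big)
\]
is positive on $\rr$, and $Q$ is real, of degree $m-1$ and coprime to $P$. As
$\epsilon\to0$,
\begin{align*}
F(t)&\to f(t)&&\text{near }t=\pm1,\\
F(a_j+\epsilon u)&\to y_j+f(u)&&\text{near }u=\pm1,\\
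\epsilon^{-1/2}\big(F(a_j+\epsilon^{1/2}u)-y_j\big)&\to f'(a_j)u+2/u
&&\text{near }u=\pm\sqrt{2/f'(a_j)},
\end{align*}
uniformly on complex neighborhoods. Each limit has simple critical points at
the indicated places. This yields $2+4(r-1)=2m-2$ real critical points of $F$,
so it yields all of the critical points. In increasing order of their values,
they are:
\begin{itemize}
\item $r$ local minima, with values near $-1,\,y_1-1,\dots,y_{r-1}-1$,
\item for $j=1,\dots,r-1$, a local maximum with value just below $y_j$,
followed by a local minimum with value just above $y_j$,
\item $r$ local maxima, with values near $1,\,y_1+1,\dots,y_{r-1}+1$.
\end{itemize}
These values are distinct and non-zero. In particular $Q$ has simple roots. By
Lemma~\ref{lem:model}, the function $F$ comes from the real data $U=E(P,Q)$,
$T=t$, $b=1$, and these satisfy (G).

As $y$ increases, the number of points of $\rr\pp^1$ at which $F=y$ rises from
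$0$ to $m$ in steps of two, then alternates between $m-2$ and $m$, and then
falls back to $0$. The number of real roots of $\chi_c$ is the smaller of the
two numbers adjacent to the critical value $F(c)$. Moreover $Q=F(c)P$ at these
roots, so $Q$ has the same sign at all of them. It follows that each of the
$m-2$ critical points in the middle group has weight $1$. In each of the two
outer groups, $\chi_c$ has $0,2,\dots,2r-2$ real roots, and the weights add up
to
\[
2^{1-r}\big(2+2+2^2+\dots+2^{r-1}\big)=2.
\]
So the sum of all the weights is $m+2$.

Condition (G) and the weights are unchanged by small real perturbations, so the
same sum occurs for some general real $L_1,L_2,L_3,K$. Together with
(\ref{eq:real count}) and Proposition~\ref{prop:bound}, this gives
$N^{\rr}=(m+2)2^{m-3}$ and proves Theorem~\ref{thm:schubert}.

\subsection{Complete flags}

\begin{proof}[Proof of Corollary \ref{cor:complete}]
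Let $Z_n$ be the variety of complete isotropic flags in $\cc^{2n}$. Pull the
four Schubert varieties of Example~\ref{ex:80} back along $Z_6\to X_6$. By
Lemma~\ref{lem:fibers} there is a fifth Schubert variety in $Z_6$ which meets
each fiber over a dense open subset of $X_6$ in a single point. After adding a
general real translate of it, each of the $80$ solutions has a unique lift to
$Z_6$, which is real if and only if the solution is. This proves the case
$n=6$.

For $n>6$, the map that remembers only the first $n-6$ subspaces of a flag in
$Z_n$ has fiber $Z_6$. This fiber is itself a Schubert variety. Take it
together with the lifts, given by Lemma~\ref{lem:fibers}, of the five Schubert
varieties above. The solutions of the resulting problem are the solutions of a
general real instance of the problem on $Z_6$, and every general real instance
arises in this way.
\end{proof}

\section{Proof of Theorem \ref{thm:curves}}\label{sec:curves}

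\subsection{The curves}

The set $\Omega_j(L)$ is the image of the irreducible variety of triples
$\ell\subset S\subset\Lambda$ with $S\subset L$ of dimension $j$. As in
\S\ref{subsec:varieties}, it is therefore a Schubert variety. We will find that
the maps with smooth domain which satisfy the four general constraints form a
finite non-empty set. By Kleiman's theorem, applied to the evaluation map of
$\mm_{0,4}(Y_n,d)$, the codimensions then add up to
$\dim\overline{\mm}_{0,4}(Y_n,d)$. By
\cite[Lemma~14]{fulton-pandharipande} there are no other solutions.

Use Lemma~\ref{lem:normal} to put $L_1,L_2,L_3$ in standard form and to write
$L_4=\{(x,Tx)\}$. Since $L_4$ is general, the self-adjoint operator $T$ has $n$
distinct eigenvalues, none of which is $0$ or $1$.

Let $z\mapsto(\ell(z),\Lambda(z))$ be a map $\pp^1\to Y_n$ of class $d$
satisfying the constraints. The lines $\ell(z)$ sweep out a plane $\Pi$ which
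meets all four $L_i$. By Lemma~\ref{lem:doubles},
$\Pi=\langle e\rangle\oplus\langle e\rangle$ where $e$ is an eigenvector of
$T$, say with eigenvalue $\lambda$. After reparameterizing,
\[
\ell(z)=\langle(e,ze)\rangle,
\]
and the marked points are $z=0,\infty,1,\lambda$. Since $q(e,e)\neq0$, the
plane $\Pi$ is symplectic and $\Pi^\perp=e^\perp\oplus e^\perp$.

The subspaces $\Lambda(z)$ trace a line in the Grassmannian, so they have a
common subspace $S$ of dimension $n-1$. It is isotropic and orthogonal to every
$\ell(z)$. Hence $S$ is a Lagrangian subspace of $\Pi^\perp$, and
\[
\Lambda(z)=\ell(z)\oplus S.
\]
Conversely, every eigenvector $e$ and every Lagrangian $S\subset\Pi^\perp$
define a map of class $d$ by these formulas.

Each $L_i$ is the direct sum of its intersections with $\Pi$ and with
$\Pi^\perp$. So the constraints say that $S$ meets $L_1,L_2,L_3$ in dimension
at least $s$, and meets $L_4$ in dimension at least $s-1$. By
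Lemma~\ref{lem:doubles}, this means that $S=W\oplus W$, where
$W\subset e^\perp$ is an isotropic subspace of dimension $s$ with
\[
\dim\{x\in W:Tx\in W\}\geq s-1.
\]

Choose a cyclic vector for $T$, real if the $L_i$ are real. By
Lemma~\ref{lem:model} we may identify $(U,q,T)$ with $E(P,Q)$, where
$P=\det(t-T)$. Put $\chi=P/(t-\lambda)$. The eigenvector $e$ is a multiple of
$\chi$, and $e^\perp$ is the ideal generated by $t-\lambda$. The map
$f\mapsto(t-\lambda)f$ is an isometry
\begin{equation}\label{eq:curve reduction}
E\big(\chi,(t-\lambda)Q\big)\simeq e^\perp
\end{equation}
commuting with multiplication by $t$. By Proposition~\ref{prop:almost}(a) there
are $2^{2s-1}=2^{n-2}$ choices of $W$ for each eigenvalue. Thus
$N=n\,2^{n-2}$.

\subsection{The real curves}

Suppose the $L_i$ are real. A solution is real if and only if $\lambda$ and $W$
are real. Call a real root $\lambda$ of $P$ \emph{admissible} if
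$(\mu-\lambda)Q(\mu)$ has the same sign for all the real roots
$\mu\neq\lambda$ of $P$. By (\ref{eq:curve reduction}) and
Proposition~\ref{prop:almost}(b), real solutions occur only over admissible
roots.

Suppose $\lambda_1<\lambda_2<\lambda_3$ were all admissible. Their
admissibility gives, respectively,
\[
Q(\lambda_2)Q(\lambda_3)>0,\qquad Q(\lambda_1)Q(\lambda_3)<0,\qquad
Q(\lambda_1)Q(\lambda_2)>0.
\]
This is impossible, since the product of the three left hand sides is a square.
So at most two roots are admissible, and $N^{\rr}\leq2\cdot2^{n-2}$.

To attain the bound, let $P$ have $n$ distinct real roots other than $0$ and
$1$, and take $U=E(P,1)$. The smallest and the largest root are admissible. By
Proposition~\ref{prop:almost}(b), each contributes
$2^{s-1}\cdot2^s=2^{n-2}$ real solutions. This persists under small real
perturbations of the $L_i$, so $N^{\rr}=2^{n-1}$ and Theorem~\ref{thm:curves}
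is proved.

\section{Lagrangians and Quadratic Forms}\label{sec:tools}

In this section $\kk$ is $\rr$ or $\cc$.

\subsection{Normal forms}

\begin{lem}\label{lem:normal}
Let $L_1,L_2,L_3$ be pairwise transverse Lagrangians in a symplectic vector
space $(M,\omega)$ over $\kk$.

(a) There is a space $U$ with a non-degenerate symmetric form $q$, and an
identification $M=U\oplus U$, such that
\[
\omega\big((x,y),(x',y')\big)=q(x,y')-q(y,x')
\]
and $L_1=U\oplus0$, $L_2=0\oplus U$, $L_3=\{(x,x)\}$.

(b) The Lagrangians transverse to $L_2$ are the graphs $\{(x,Tx)\}$ of the
self-adjoint operators $T$.

(c) The isotropic subspaces $K$ of dimension $\dim U-1$ with $K\cap L_2=0$ are
the subspaces $\{(x,Tx):q(b,x)=0\}$, where $T$ is self-adjoint and $b\neq0$.
\end{lem}

\begin{proof}
The subspace $L_3$ is the graph of an isomorphism $\gamma:L_1\to L_2$. Take
$U=L_1$, identify $L_2$ with $U$ using $\gamma$, and set
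$q(x,y)=\omega(x,\gamma y)$. This form is symmetric because $L_3$ is isotropic,
which gives (a). Part (b) follows from the formula for $\omega$. For (c), the
Lagrangians containing $K$ form a projective line, and $K^\perp\cap L_2$ is
one-dimensional. So exactly one of these Lagrangians meets $L_2$, and $K$ is a
hyperplane in any of the others.
\end{proof}

\begin{lem}\label{lem:doubles}
A subspace $S\subset U\oplus U$ of dimension $2j$ meets each of $L_1,L_2,L_3$
in dimension at least $j$ if and only if $S=W\oplus W$ with $\dim W=j$. In this
case $S$ is isotropic if and only if $W$ is, and the intersection of $S$ with
the graph of $T$ is isomorphic to $\{x\in W:Tx\in W\}$.
\end{lem}

\begin{proof}
The conditions for $L_1$ and $L_2$ say that $S=W\oplus W'$ with
$\dim W=\dim W'=j$. Then $S\cap L_3\simeq W\cap W'$, so the condition for $L_3$
says that $W=W'$. The rest is immediate.
\end{proof}

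\subsection{Operators with a cyclic vector}

\begin{defn}\label{def:E}
Let $P,Q\in\kk[t]$ be coprime, with $P$ monic. We write $E(P,Q)$ for the space
$\kk[t]/(P)$ with the symmetric form
\[
\langle f,g\rangle=\sum_{\lambda\in\cc,\ P(\lambda)=0}
\Res_{t=\lambda}\frac{fgQ}{P}\,dt.
\]
This form is non-degenerate, and multiplication by $t$ is self-adjoint.
\end{defn}

\begin{lem}\label{lem:model}
Let $T$ be a self-adjoint operator on $(U,q)$ with a cyclic vector $b$. Put
$P=\det(t-T)$ and $Q=P\cdot q(b,(t-T)^{-1}b)$. Then $P$ and $Q$ are coprime, and
$f\mapsto f(T)b$ is an isometry $E(P,Q)\to U$ which takes multiplication by $t$
to $T$. Conversely, every coprime pair with $P$ monic and $\deg Q<\deg P$ arises
in this way, from $U=E(P,Q)$, $T=t$ and $b=1$.
\end{lem}

\begin{proof}
The map is an isomorphism of $\kk[t]$-modules because $b$ is cyclic. By Cauchy's
formula,
\[
q\big(f(T)b,g(T)b\big)=q\big(b,(fg)(T)b\big)
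=\sum_\lambda\Res_{t=\lambda}fg\cdot q\big(b,(t-T)^{-1}b\big)\,dt.
\]
If $P$ and $Q$ had a common root $\lambda$, then $P/(t-\lambda)$ would lie in
the kernel of this form, which is impossible. For the converse, the residue
theorem gives $\langle1,(z-t)^{-1}\rangle=Q(z)/P(z)$ whenever $P(z)\neq0$.
\end{proof}

\subsection{Almost invariant subspaces}\label{subsec:almost}

Let $\chi$ be a monic polynomial of degree $2s\geq2$ with simple roots, let $Q$
be coprime to $\chi$, and let $E=E(\chi,Q)$ over $\cc$. We call a subspace
$W\subset E$ \emph{almost invariant} if it is isotropic of dimension $s$ and
\[
\dim\{f\in W:tf\in W\}\geq s-1.
\]

\begin{prop}\label{prop:almost}
(a) The almost invariant subspaces are the spaces
\[
W_h=\operatorname{span}(h,th,\dots,t^{s-1}h),
\]
where $h\in E$ and $h^2Q$ is a non-zero constant in $E$. The subspace $W_h$
determines $h$ up to a scalar. There are exactly $2^{2s-1}$ such subspaces.

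(b) Suppose $\chi$ and $Q$ are real. Let $p_+$ and $p_-$ be the numbers of real
roots of $\chi$ at which $Q$ is positive and negative. Then the number of real
almost invariant subspaces is
\[
2^{s-1}\big(2^{p_+/2}\,\delta_{p_-,0}+2^{p_-/2}\,\delta_{p_+,0}\big).
\]
\end{prop}

\begin{proof}
We prove (a). Let $W$ be almost invariant, so that $(tW+W)/W$ has dimension at
most one. Put
\[
W^{(j)}=\{f:f,tf,\dots,t^jf\in W\}.
\]
Then $W^{(j+1)}$ is the kernel of the map $W^{(j)}\to(tW+W)/W$ given by
$f\mapsto t^{j+1}f$. It follows that $W^{(s-1)}$ contains a non-zero element
$h$.

For any $h\in E$, the span of $h,th,\dots,t^{s-1}h$ is isotropic if and only if
\[
\sum_{\chi(\lambda)=0}\frac{\lambda^j}{\chi'(\lambda)}\,h(\lambda)^2Q(\lambda)=0
\qquad\text{for }0\leq j\leq2s-2.
\]
By the Vandermonde determinant, these are $2s-1$ independent linear equations
in the $2s$ numbers $h(\lambda)^2Q(\lambda)$. They hold when these numbers are
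all equal, since the residues of $t^j\,dt/\chi$ add up to zero. So they hold if
and only if $h^2Q$ is constant in $E$. For our element $h\neq0$ the constant is
non-zero. Hence $h$ is invertible, $W_h$ has dimension $s$, and $W=W_h$.
Conversely, every $W_h$ as in the statement is almost invariant.

If $f$ is a polynomial of degree less than $s$, then $t^{s-1}f$ has degree less
than $2s$, so no reduction modulo $\chi$ is needed to compute it. It has degree
less than $s$ only if $f$ is constant. Thus
$W_h^{(s-1)}=\langle h\rangle$, and $W_h$ determines $h$ up to a scalar. We may
normalize $h^2Q=1$. This leaves two choices for each of the $2s$ values
$h(\lambda)$, up to an overall sign.

We prove (b). The subspace $W_h$ is real if and only if the line
$\langle h\rangle$ is real. A real line contains exactly two real elements,
$\pm h$, for which $h^2Q$ is $1$ or $-1$. The equation $h^2Q=1$ has no real
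solutions unless $p_-=0$. If $p_-=0$, a real solution is given by a choice of
square root at each of the $p_+$ real roots and at each of the $s-p_+/2$ pairs
of conjugate roots. This gives $2^{s+p_+/2}$ solutions, and so $2^{s-1+p_+/2}$
lines. The equation $h^2Q=-1$ is treated in the same way.
\end{proof}

\subsection{Schubert varieties in a fiber}

\begin{lem}\label{lem:fibers}
Let $H\subset H'$ be real parabolic subgroups of a split group $G$, and let
$Z=H'/H$ be the fiber of $\pi:G/H\to G/H'$ over the base point. For each real
Schubert variety $\Omega\subset Z$ there is a real Schubert variety
$\widetilde\Omega\subset G/H$ such that, for general $g\in G(\rr)$, the
intersection $g\widetilde\Omega\cap Z$ is a general real translate of $\Omega$.
If $\Omega$ is a point, $\widetilde\Omega$ meets each fiber of $\pi$ over a
dense open set in a single point.
\end{lem}

\begin{proof}
Choose a real Levi subgroup of $H'$, and let $R$ be the unipotent radical of the
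corresponding opposite parabolic. The action map $R\times Z\to G/H$ is an open
embedding onto the preimage of the big cell of $G/H'$. Let $\widetilde\Omega$ be
the closure of $R\,\Omega$. It is irreducible, and is stable under the Borel
subgroup of $G$ generated by $R$ and a real Borel subgroup of the Levi which
preserves $\Omega$. So it is a real Schubert variety, and over the big cell it
coincides with $R\times\Omega$. This proves the last statement. A general
$g\in G(\rr)$ factors as $g=hu$ with $u\in R(\rr)$ and $h\in H'(\rr)$ general,
and then $g\widetilde\Omega\cap Z=h\Omega$.
\end{proof}

\end{document}
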